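\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,tikz}

\newcommand{\BR}{\mathbb{R}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BT}{\mathbb{T}}
\newcommand{\sph}{\mathbf{S}^1}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\i}{\mathrm{i}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]

\title[Attenuated $X$-ray inversion from almost parallel chords]
{Local inversion of the 2D attenuated $X$-ray transform from almost
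parallel chords of an arc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the planar attenuated $X$-ray transform on the oriented lines which
enter and leave a convex domain through a given boundary arc, and whose
direction is arbitrarily close to that of the chord of the arc. From these
data we recover a square integrable source in the convex hull of the arc. The
attenuation is real and bounded, and is needed only in that hull. We deduce
that the transform is locally injective, and satisfies the support theorem of
Boman and Quinto, without any analyticity assumption. The latter results also
hold for H\"older continuous matrix attenuations. The proof combines
holomorphic integrating factors with a symmetry of the transport equation on a
circle of complex directions.
\end{abstract}

\maketitle

\section{Introduction}

We consider the recovery of a planar source from a small part of its
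attenuated $X$-ray transform. For complete data the problem was solved by
Arbuzov, Bukhgeim and Kazantsev \cite{ABK} and by Novikov \cite{novikov}.
Restricted sets of directions, with all the lines of each available direction
measured, are treated in \cite{novikov,bal,rullgard}.

Here both the direction and the position of the lines are restricted. Let
$\Omega\subset\BR^2$ be a bounded convex domain, cut by a chord $L$ into two
subdomains $\Omega^\pm$, and let $\Lambda=\partial\Omega^+\setminus\overline L$.
Fujiwara, Sadiq and Tamasan \cite[Theorem 1.1]{FST} reconstruct a source $f$
in $\Omega^+$ from \emph{all} the oriented lines which leave $\Omega$ through
$\Lambda$. They assume that $\Omega$ is strictly convex and $C^2$, that $f$ and
the attenuation $a$ are $C^{1,\mu}$ with $\mu>1/2$, and that $a$ is known in
all of $\Omega$. They treat scattering media, with measurements of the same
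kind, in \cite{FST21,FST23}. These works, like the Carleman formulas in
\cite{AB}, rest on Bukhgeim's $A$-analytic maps, which are built from angular
Fourier coefficients. They therefore call for every direction at each point of
the arc, and in particular for both orientations of each of its chords. We
discard all the lines which cross $L$. Of the remaining ones we keep only those
almost parallel to $L$, and in only one orientation; see Figure~\ref{fig}.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=1.1,>=latex]
\draw[thick] (0,0) circle (2);
\draw[thick,red] (172:2)--(8:2);
\draw[->,blue] (162:2)--(26:2);
\draw[->,blue] (153:2)--(19:2);
\draw[->,blue] (128:2)--(54:2);
\node at (0,2.3) {$\Lambda$};
\node at (0,1.2) {$\Omega^+$};
\node at (0,-1.1) {$\Omega^-$};
\node[red] at (0,0) {$L$};
\draw[->] (2.5,1)--(3.4,1) node[right] {$\theta_0$};
\end{tikzpicture}
\caption{The measured lines: chords of $\Lambda$ with direction near
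$\theta_0$.}\label{fig}
\end{figure}

With such data, uniqueness is already an instance of the \emph{local
injectivity} problem for weighted Radon transforms: if $f$ is supported in
$\{y\ge x^2\}$ and its transform vanishes on the lines near the $x$-axis, must
$f$ vanish near the origin? The answer is affirmative for constant weights
\cite{strichartz}, for real analytic weights \cite{BQ}, and for weights
satisfying a differential equation of Gindikin \cite{boman10}. Boman showed
that it is negative for a dense set of smooth positive weights
\cite{boman93,boman11}, and the extent of the class of good weights is left
open in \cite{AnderssonBoman}. The more recent support theorems concern
constant attenuation \cite{DO}, analytic scalar or matrix weights
\cite{MST,CJR}, or smooth weights in dimension at least three \cite{PSUZ}; see
the survey \cite{JR}. To our knowledge, the planar question was open for
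attenuations of class $C^\infty$.

Let $a\in L^\infty(\BR^2)$ and $f\in L^2(\BR^2)$ have compact support. For an
oriented line $\ell$ of direction $\theta\in\sph$, set
\begin{equation}\label{Xa}
X_af(\ell)=\int_\ell W(z,\theta)f(z)\,|dz|,
\end{equation}
where $W=e^{-Da}$ and $Da(z,\theta)=\int_0^\infty a(z+t\theta)\,dt$. This is
the outgoing value on $\ell$ of the solution to
\begin{equation}\label{transport}
\theta\cdot\nabla u+au=f
\end{equation}
with zero incoming value. If $a$ is an $N\times N$ matrix and $f$ takes values
in $\BC^N$, then $W$ in \eqref{Xa} denotes the solution of
$\theta\cdot\nabla W=Wa$ which equals $I$ once the line has left $\supp a$ for
the last time. Functions given on a subset of the plane are extended by zero.

Our main result is proved in Section \ref{sec:rec}.

\begin{theorem}\label{main}
Let $\Omega$, $L$, $\Omega^+$, $\Lambda$ be as above, and let $\theta_0$ be one
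of the two unit vectors parallel to $L$. Let $\Theta\subset\sph$ be a
measurable set of Lebesgue density one at $\theta_0$, for example an
arbitrarily short open arc containing $\theta_0$. Let $a\in L^\infty(\Omega)$
be real valued, and known in $\Omega^+$. Then, for any $f\in L^2(\Omega)$, the
procedure at the end of Section~\ref{sec:rec} reconstructs $f|_{\Omega^+}$ from
the values of $X_af$ on the lines with direction in $\Theta$ which both enter
and leave $\Omega$ through $\Lambda$.
\end{theorem}

This contains \cite[Theorem 1.1]{FST}, and it covers the discontinuous
coefficients used in the numerical experiments of that paper. The region
$\Omega^+$ cannot be enlarged, since the measured lines do not meet
$\Omega^-$. The same method gives the following support theorem.

\begin{theorem}\label{support}
Let $a$ have compact support, and be either
\begin{enumerate}
\item[(i)] real valued, measurable and bounded (with $N=1$), or
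\item[(ii)] H\"older continuous, with values in the complex $N\times N$
matrices.
\end{enumerate}
Let $f\in L^2(\BR^2;\BC^N)$ have compact support. Let $\cU$ be an open
connected set of oriented lines, at least one of which misses $\supp f$. If
$X_af=0$ almost everywhere in $\cU$, then no line of $\cU$ meets $\supp f$. In
particular, $X_a$ is locally injective.
\end{theorem}

Several of our tools are known. Complex directions are used as in
\cite{novikov}. The scalar integrating factor is essentially that of
\cite{natterer,novikov,BS}, and matrix factors appear in \cite{novikovNA}. We
also use Green operators of Faddeev type \cite{faddeev}, the
Carleman--Goluzin--Krylov formula \cite{aizenberg}, and Phragm\'en's inversion
of the Laplace transform \cite[Section 2.3]{ABHN}. Exponential decay is
propagated through a half-plane in the spirit of Kashiwara's watermelon
theorem, which is applied to the non-attenuated transform in \cite{CDR}.

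The new part of the argument is the following. We parametrize the directions by
a complex number $p$, so that $p=\infty$ corresponds to $\theta_0$ and $p=0$ to
the unmeasured direction $-\theta_0$. On the circle $|p|=1$, which separates
the two, the data determine half of the Fourier modes of a special solution to
the transport equation, up to an exponentially small error. The reflection
$p\mapsto-1/p$ of this circle only changes the sign of the attenuation. In a
thin layer this lets us recover the other half of the modes by a Neumann
series.

Section \ref{sec:pre} introduces the Green operators and the integrating
factors. In Section~\ref{sec:rec} we reconstruct the source in one layer, and
then in $\Omega^+$. Section \ref{sec:supp} contains the proof of Theorem
\ref{support} and an application to the non-abelian $X$-ray transform. We work
with exact data and make no claim on stability or on numerical performance.
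For local data of this kind, H\"older estimates fail already when $a=0$
\cite{AnderssonBoman}.

\section{Preliminaries}\label{sec:pre}

We write $z=(x,y)$, $\BC_\pm=\{\pm\im p>0\}$ and $\BT=\{|p|=1\}$, with the
normalized arc length $dm$ on $\BT$. The Fourier transform in $x$ is
$\widehat F(\xi,y)=\int e^{-\i\xi x}F(x,y)\,dx$. In this section $a\in L^\infty$
and $f\in L^2$ are matrix and vector valued, and are supported in a rectangle
\[
Q=[-R,R]\times[-b,b].
\]

We use the following classical facts on Hardy spaces \cite{duren,garnett}.
\begin{enumerate}
\item[(H1)] A bounded holomorphic function in a half-plane or a half-disc has
nontangential limits almost everywhere. In a half-disc, Cauchy's formula holds
with these boundary values. In $\BC_\pm$, the function belongs to
$H^2(\BC_\pm)$ if its boundary values belong to $L^2(\BR)$.
\item[(H2)] (Paley--Wiener) The map
$\varphi\mapsto(2\pi)^{-1/2}\int_0^\infty e^{\pm\i pr}\varphi(r)\,dr$ is
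unitary from $L^2(0,\infty)$ onto $H^2(\BC_\pm)$.
\item[(H3)] (Carleson embedding)
$\int_{\BT\cap\BC_\pm}|g|^2dm\le C\int_\BR|g|^2dp$ for $g\in H^2(\BC_\pm)$.
\item[(H4)] (Fej\'er--Riesz inequality, dual form) For $g\in L^2(-1,1)$,
\[
\sum_{n\ge0}\Big|\int_{-1}^1g(t)t^n\,dt\Big|^2\le\pi\int_{-1}^1|g|^2\,dt.
\]
\end{enumerate}

For $p\in\BC\setminus\{0\}$ let
\[
\kappa=\frac12\Big(p-\frac1p\Big),\qquad
\sigma=\frac12\Big(p+\frac1p\Big),\qquad
\cD_p=\partial_y+\kappa\partial_x .
\]
Then $\sigma^2=1+\kappa^2$, and
\begin{equation}\label{imkappa}
\im\kappa=\tfrac12(1+|p|^{-2})\im p .
\end{equation}
For real $p$, the vector $\theta(p)=(\kappa,1)/\sigma=(p^2-1,2p)/(p^2+1)$ runs
through all the non-horizontal directions, and
$\cD_p=\sigma\,\theta(p)\cdot\nabla$. Hence \eqref{transport} becomes
$(\cD_p+\sigma a)(u/\sigma)=f$. On $\BT$ we have $\kappa=\i\im p$ and
$\sigma=\re p$.

For $p\in\BC_\pm$ and $F\in L^2(Q)$ define
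\[
G_pF=\frac{\pm1}{2\pi\i\,(x-\kappa y)}*F .
\]
In the complex coordinate $x-\kappa y$, the operator $\cD_p$ is a multiple of
the Cauchy--Riemann operator and $G_p$ is the corresponding Cauchy transform.
Thus $G_pF\in H^1_{loc}(\BR^2)$, and by Liouville's theorem it is the only
solution of $\cD_pv=F$ which tends to zero at infinity. The Fourier transform
of the kernel in $x$ gives
\begin{equation}\label{Ghat}
\widehat{G_pF}(\xi,y)=\int_{-b}^b\big(\one_{y'<y}-\one_{\pm\xi>0}\big)
e^{-\i\kappa\xi(y-y')}\,\widehat F(\xi,y')\,dy' .
\end{equation}
For nonreal $c$, convolution with $1/(2\pi\i(t-c))$ is a contraction of
$L^2(\BR_t)$. We apply this in $x$, or in $y$, and use Minkowski's inequality
in the other variable, to obtain
\begin{equation}\label{Gnorm}
\norm{G_p}_{L^2(Q)\to L^2(Q)}\le\min\{2b,\;2R/|\kappa|\}.
\end{equation}

For $p\in\BT\setminus\BR$ and $\tau>0$ set
\[
G_p^\tau=e^{\phi}G_pe^{-\phi},\qquad
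\phi=\frac{\i\tau(x-\kappa y)}{\im p}=\frac{\i\tau x}{\im p}+\tau y .
\]
The conjugation shifts the frequency $\xi$ by $\tau/\im p$, so that
\begin{equation}\label{Gtau}
\widehat{G^\tau_pF}(\xi,y)=\int_{-b}^b
\big(\one_{y'<y}-\one_{\xi\im p>\tau}\big)
e^{-\i\kappa\xi(y-y')}\,\widehat F(\xi,y')\,dy' .
\end{equation}
Since $|e^\phi|=e^{\tau y}$, the bound \eqref{Gnorm} yields
\begin{equation}\label{Gtaunorm}
\norm{e^{-\tau y}G^\tau_pF}_{L^2(Q)}\le2b\norm{e^{-\tau y}F}_{L^2(Q)} .
\end{equation}

By an \emph{integrating factor} for $a$ we mean a measurable, invertible matrix
function $M(z,p)$ on $\BR^2\times(\BC\setminus\BR)$, holomorphic in $p$, such
that $M$ and $M^{-1}$ are bounded and
\begin{equation}\label{Meq}
\cD_pM=\sigma Ma
\end{equation}
in the sense of distributions, for every nonreal $p$.

\begin{prop}\label{factor}
(i) If $a$ is scalar and real valued, then $M=\exp(\sigma G_pa)$ is an
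integrating factor.

(ii) Let $0<\gamma<1$ and $Q=[-1,1]^2$. If $\norm{a}_{C^\gamma(\BR^2)}$ is
sufficiently small, then $a$ has an integrating factor.
\end{prop}

\begin{proof}
(i) The function $h=\sigma G_pa$ is holomorphic in $p$. For fixed $p$ it lies
in $L^\infty\cap H^1_{loc}$, so the chain rule gives \eqref{Meq}. In the
convolution we use the polar coordinates $z'=z-\rho\,\theta(q)$, with $\rho>0$
and $q\in\BR$. Then $dz'=2\rho\,d\rho\,dq/(1+q^2)$ and
\[
(x-x')-\kappa(y-y')=\rho\,\frac{(q-p)(q+1/p)}{1+q^2}.
\]
Therefore, for $p\in\BC_\pm$,
\[
h(z,p)=\frac{\pm1}{2\pi\i}\int_\BR
\Big(\frac1{q-p}-\frac1{q+1/p}\Big)Da(z,-\theta(q))\,dq .
\]
Since $Da$ is real, $2\re h$ is the difference between the values at $p$ and at
$-1/p$ of the Poisson integral of $q\mapsto Da(z,-\theta(q))$. Hence
$|\re h|\le\norm{a}_\infty\operatorname{diam}Q$.

(ii) Put $\norm{F}_x=\sup_y\norm{F(\cdot,y)}_{C^\gamma(\BR)}$, and define
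$\norm{F}_y$ symmetrically. By the Plemelj--Privalov theorem \cite{musk}, the
Cauchy integral maps $C^\gamma$ functions supported in $[-1,1]$ boundedly into
$C^\gamma(\BC_\pm)$. Arguing as for \eqref{Gnorm}, we find for $F$ supported in
$Q$ that
\[
\norm{G_pF}_x\le C_\gamma\norm{F}_x,\qquad
\norm{G_pF}_y\le C_\gamma|\kappa|^{-1}\norm{F}_y .
\]
Let $M_0=I$ and $M_{j+1}=\sigma G_p(M_ja)$. These functions are holomorphic in
$p$. Use the first norm when $|\kappa|\le1$ and the second when $|\kappa|>1$.
Since $|\sigma|\le\sqrt2\max\{1,|\kappa|\}$, we get
$|M_j|\le(C\norm{a}_{C^\gamma})^j$ uniformly in $z$ and $p$. If
$C\norm{a}_{C^\gamma}\le1/3$, then $M=\sum_jM_j$ satisfies $|M-I|\le1/2$ and
$M=I+\sigma G_p(Ma)$, which implies \eqref{Meq}.
\end{proof}

Let $M$ be an integrating factor. By (H1) and Fubini's theorem, for almost
every real $p$ the nontangential limits $M_\pm(z,p)$ from $\BC_\pm$ exist for
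almost every $z$. By bounded convergence they satisfy \eqref{Meq}, that is,
$\theta(p)\cdot\nabla M_\pm=M_\pm a$. Hence, on almost every line $\ell$ of
direction $\theta(p)$,
\begin{equation}\label{cpm}
M_\pm(z,p)=c_\pm(\ell)\,W(z,\theta(p)),
\end{equation}
where $c_\pm(\ell)$ is an invertible matrix which does not depend on $f$.

\begin{lemma}\label{mulemma}
For $p\in\BT\setminus\BR$ and $\tau>0$, the function
$\mu_\tau=M^{-1}G^\tau_p(Mf)$ satisfies
\begin{equation}\label{mueq}
(\cD_p+\sigma a)\mu_\tau=f,\qquad
\mu_\tau+G_p^\tau(\sigma a\mu_\tau)=G_p^\tau f .
\end{equation}
\end{lemma}

\begin{proof}
Since $\cD_p$ is elliptic, $M$ and $M^{-1}$ lie in $L^\infty\cap H^1_{loc}$,
and $\cD_pM^{-1}=-\sigma aM^{-1}$. As $\cD_p\phi=0$, the product rule gives the
first equation. The function $e^{-\phi}\mu_\tau=M^{-1}G_p(Me^{-\phi}f)$ tends
to zero at infinity, and $\cD_p$ maps it to $e^{-\phi}(f-\sigma a\mu_\tau)$. It
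therefore equals $G_p\big(e^{-\phi}(f-\sigma a\mu_\tau)\big)$, which is the
second equation.
\end{proof}

\section{Partial source reconstruction}\label{sec:rec}

We first recover the source in a thin layer. Let $\ell(s,k)$ be the line
$y+kx=s$, oriented by increasing $x$. Up to and including Theorem \ref{layer}
we assume that
\begin{equation}\label{hyp}
\begin{gathered}
a\in L^\infty(Q)\text{ has an integrating factor }M,\qquad
4b\norm{a}_\infty\le1,\\
f\in L^2(Q),\qquad f=0\text{ for }y<0 .
\end{gathered}
\end{equation}
We fix $0<\delta\le b$ and a measurable set $\Sigma\subset\BR$ of density one
at $0$. The data are
\begin{equation}\label{data}
g(s,k)=X_af(\ell(s,k)),\qquad s<2\delta,\quad k\in\Sigma .
\end{equation}
By discarding some of them we may assume that
$\Sigma\subset(-\epsilon,\epsilon)$, where $\epsilon=\min\{1/2,\delta/R\}$. We
write $\norm f$ for the $L^2$ norm. Constants $C$ depend only on $Q$ and on the
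bounds for $M$ and $M^{-1}$.

The central object is
\begin{equation}\label{T}
T(\xi,p)=\int_Qe^{-\i\xi(x-\kappa y)}M(z,p)f(z)\,dz,\qquad
\pm\xi>0,\quad p\in\BC_\pm .
\end{equation}
On the support of $f$ the exponential has modulus $e^{-\xi y\im\kappa}\le1$.
Thus $T(\xi,\cdot)$ is bounded and holomorphic in $\BC_\pm$, and its boundary
values are given by \eqref{T} with $M_\pm$ in place of $M$.

For real $p$, the vector $(1,-\kappa)/\sigma$ is a unit normal to $\theta(p)$.
So $T(\xi,p)$ is the one dimensional Fourier transform, at the frequency
$\sigma\xi$, of the projection of $M_\pm f$ along $\theta(p)$. This projection
has $L^2$ norm at most $C\norm f$. By Plancherel's theorem,
\begin{equation}\label{Tbound}
\int_\BR|T(\xi,p)|^2d\xi\le\frac{C\norm f^2}{|\sigma|}
\le\frac{C\norm f^2}{1+|p|}\qquad\text{for a.e. }p\in\BR .
\end{equation}

Let $w(p)=(1\mp\i p)^{1/4}$ in $\BC_\pm$, with the principal branch. Let $\cY$
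be the space of measurable functions $\Psi(\xi,p)$ such that
$\Psi(\xi,\cdot)/w\in H^2(\BC_\pm)$ for almost every $\xi$ with $\pm\xi>0$, and
\[
\norm{\Psi}_\cY^2=\int_\BR\int_\BR|\Psi(\xi,p)|^2(1+p^2)^{-1/4}\,dp\,d\xi<\infty .
\]
By \eqref{Tbound} and (H1), $\norm T_\cY\le C\norm f$. By (H2), for almost
every $\xi$ there is $\varphi(\xi,\cdot)\in L^2(0,\infty)$ with
\begin{equation}\label{PW}
T(\xi,p)=w(p)\int_0^\infty e^{\i\xi pr}\varphi(\xi,r)\,dr .
\end{equation}
We split this integral at $r=\delta$, and set
\begin{equation}\label{split}
T^\flat=w\int_0^\delta e^{\i\xi pr}\varphi(\xi,r)\,dr,\qquad
T^\sharp=T-T^\flat,\qquad \widetilde T=e^{-\i\xi p\delta}\,T^\sharp .
\end{equation}
By (H2) again, $T^\flat$, $T^\sharp$ and $\widetilde T$ belong to $\cY$, with
norms at most $\norm T_\cY$.

\subsection*{The data determine $T^\flat$}
Fix $\xi$ for which \eqref{PW} holds, and let $\pm$ be its sign. For large
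$\nu>0$ put
\[
\zeta=\frac12\Big(\nu+\frac{\xi^2}{\nu}\Big),\qquad
k_\nu=\frac{\i\xi}{\zeta},\qquad
\Phi(k)=\frac{\pm1}{\pi\i}\int_\Sigma\frac{dt}{t-k}\quad(k\in\BC_\pm).
\]
On the real axis, $\Phi$ denotes the boundary value from $\BC_\pm$. From the
data we form
\begin{align}
F^0_\nu(k)&=\frac{1}{\sqrt{1+k^2}}\int_{-\infty}^{2\delta}
e^{-\zeta s}c_\pm(\ell(s,k))\,g(s,k)\,ds,\qquad k\in\Sigma,\label{F0}\\
A(\xi,\nu)&=\frac{\pm1}{2\pi\i\,(1+\nu/|\xi|)^{1/4}}\int_\Sigma
e^{6\delta\zeta(\Phi(k)-\Phi(k_\nu))}\,\frac{F^0_\nu(k)}{k-k_\nu}\,dk .
\label{A}
\end{align}

\begin{lemma}\label{datalemma}
For almost every $\xi$ and every $0<r<\delta$,
\begin{equation}\label{phragmen}
\int_0^r\varphi(\xi,t)\,dt=\lim_{\nu\to\infty}\sum_{j=1}^\infty
\frac{(-1)^{j-1}}{j!}\,e^{j\nu r}A(\xi,j\nu).
\end{equation}
\end{lemma}

\begin{proof}
For $0<|k|<1$ let $p(k)=-(1+\sqrt{1+k^2})/k$. This is the only solution of
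$\kappa=-1/k$ with $|p|>1$. By \eqref{imkappa}, $\im p(k)$ has the sign of
$\im k$. For real $k$, $\theta(p(k))$ is the direction of $\ell(s,k)$. In the
half-disc $\Delta=\{k\in\BC_\pm:|k|<\epsilon\}$ consider the holomorphic
function
\[
F_\nu(k)=\int_Qe^{-\zeta(y+kx)}M(z,p(k))f(z)\,dz .
\]
Since $y\ge0$ on $\supp f$ and $\epsilon R\le\delta$, we have
$|F_\nu|\le Ce^{\delta\zeta}\norm f$. By \eqref{cpm}, for almost every
$k\in\Sigma$ the quantity $F^0_\nu(k)$ is the contribution of the half-plane
$y+kx<2\delta$ to the boundary value $F_\nu(k)$. Thus
\[
|F_\nu-F^0_\nu|\le Ce^{-2\delta\zeta}\norm f\quad\text{a.e. on }\Sigma .
\]
At $p=\i\nu/\xi$ we have $\kappa=\i\zeta/\xi=-1/k_\nu$. So for large $\nu$ we
have $k_\nu\in\Delta$, $p(k_\nu)=\i\nu/\xi$, and
\begin{equation}\label{laplace}
F_\nu(k_\nu)=T(\xi,\i\nu/\xi)
=(1+\nu/|\xi|)^{1/4}\int_0^\infty e^{-\nu t}\varphi(\xi,t)\,dt .
\end{equation}

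The function $\re\Phi$ is the Poisson integral of $\one_\Sigma$. On the
diameter of $\Delta$ it equals $\one_\Sigma$ almost everywhere. On the circular
part of $\partial\Delta$ it is at most $1/2$, because the diameter is seen from
there under a right angle. Since $\Sigma$ has density one at $0$,
$\re\Phi(k_\nu)\to1$ as $\nu\to\infty$. By (H1),
\[
F_\nu(k_\nu)=\frac1{2\pi\i}\int_{\partial\Delta}
e^{6\delta\zeta(\Phi(k)-\Phi(k_\nu))}\frac{F_\nu(k)}{k-k_\nu}\,dk ,
\]
and $|k-k_\nu|\ge|\xi|/\zeta$ on $\partial\Delta$ for large $\nu$. The
exponential factor has modulus $e^{o(\zeta)}$ on $\Sigma$, and modulus at most
$e^{-3\delta\zeta+o(\zeta)}$ on $\partial\Delta\setminus\Sigma$. Hence dropping
the integral over $\partial\Delta\setminus\Sigma$, and replacing $F_\nu$ by
$F_\nu^0$ on $\Sigma$, causes an error of at most
$e^{-2\delta\zeta+o(\zeta)}$. Since $2\zeta\ge\nu$, we conclude from
\eqref{laplace} that, for every $r_1<\delta$,
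\begin{equation}\label{Aerr}
A(\xi,\nu)=\int_0^\infty e^{-\nu t}\varphi(\xi,t)\,dt+O(e^{-\nu r_1}),
\qquad\nu\to\infty .
\end{equation}
The implied constant may depend on $\xi$, which is fixed.

Take $r<r_1<\delta$ and insert \eqref{Aerr} in the series \eqref{phragmen}. The
errors contribute $O\big(\exp(e^{-\nu(r_1-r)})-1\big)$, which tends to zero.
The main terms form an absolutely convergent series with sum
\[
\int_0^\infty\big[1-\exp(-e^{\nu(r-t)})\big]\varphi(\xi,t)\,dt .
\]
The bracket tends to $\one_{t<r}$ for $t\ne r$. For $\nu\ge1$ it is bounded by
$\min\{1,e^{r-t}\}$, which is in $L^2(0,\infty)$. Dominated convergence
completes the proof.
\end{proof}

\subsection*{From $T^\flat$ to half of the Fourier modes}
For $v\in L^2(Q\times\BT)$ write $v=\sum_{n\in\mathbb Z}v_n(z)p^n$, and set
\[
\Pi v=\sum_{n\ge0}v_np^n,\qquad
\norm v_\tau=\norm{e^{-\tau y}v}_{L^2(Q\times\BT)} .
\]
For $p\in\BT\cap\BC_\pm$ define
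\begin{equation}\label{S}
\cS\Psi(z,p)=\frac{M(z,p)^{-1}}{2\pi}\int_{\pm\xi>0}
e^{\i\xi(x-\kappa y)}\Psi(\xi,p)\,d\xi .
\end{equation}
For real $p$, let $\cS_\pm\Psi$ be given by the same formula with $M_\pm$. The
integrals are inverse Fourier transforms in the $L^2$ sense, and are used only
where the integrand is square integrable in $\xi$. With $q$ a real variable,
let
\begin{equation}\label{C}
\cC\Psi(z,p)=\sum_{n\ge0}\frac{p^n}{2\pi\i}\int_{|q|>1}
\big(\cS_-\Psi-\cS_+\Psi\big)(z,q)\,\frac{dq}{q^{n+1}} .
\end{equation}
Plancherel's theorem gives
\[
\int_{|q|>1}\norm{\cS_\pm\Psi(\cdot,q)}^2_{L^2(Q)}|q|^{-1/2}dq
\le C\norm\Psi_\cY^2 .
\]
We estimate the term $n=0$ in \eqref{C} by the Cauchy--Schwarz inequality, and
the terms $n\ge1$ by (H4) with $t=1/q$. This yields
\begin{equation}\label{Cbound}
\norm{\cC\Psi}_{L^2(Q\times\BT)}\le C\norm\Psi_\cY .
\end{equation}
Finally, let $\chi_\tau(\xi,p)=\one_{\xi\im p\le\tau}$ and
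\begin{equation}\label{B}
\cB_\tau\Psi=\cC\Psi+\Pi\cS(\chi_\tau\Psi).
\end{equation}
By \eqref{Cbound} and (H3), $\cB_\tau$ is bounded from $\cY$ to
$L^2(Q\times\BT)$ for each $\tau$.

\begin{lemma}\label{halflemma}
The function $\mu_\tau$ of Lemma \ref{mulemma} satisfies
\[
\big\|\Pi\mu_\tau-\cB_\tau T^\flat\big\|_\tau\le Ce^{-\tau\delta}\norm f,
\qquad\tau>0 .
\]
\end{lemma}

\begin{proof}
Let $O_\pm=\{p\in\BC_\pm:|p|>1\}$. Suppose that $V$ is holomorphic in
$\BC\setminus\BR$, that it is bounded by a multiple of $|p|^{-c}$ in
$O_+\cup O_-$ for some $c>0$, and that it has vertical limits $V_\pm$ at almost
every real point with $|q|>1$. Then the Fourier coefficients of $V|_\BT$
satisfy
\begin{equation}\label{cauchy}
V_n=\frac1{2\pi\i}\int_{|q|>1}(V_+-V_-)(q)\,\frac{dq}{q^{n+1}},\qquad n\ge0 .
\end{equation}
Indeed, apply Cauchy's theorem to $Vp^{-n-1}$ in the translated regions
$O_\pm\pm\i\eta$, let $\eta\downarrow0$ by dominated convergence, and add the
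two identities. This also applies to functions with values in $L^2(Q)$.

\emph{Step 1: $\Pi\mu_\tau=\cB_\tau T$.} The $L^2(Q)$-valued function
$\psi(p)=M^{-1}G_p(Mf)$ is holomorphic in $\BC\setminus\BR$. By \eqref{Gnorm}
its norm is at most $C\norm f/|p|$ for $|p|\ge1$. As $p$ tends vertically to a
real $q\ne0$, the kernel in \eqref{Ghat} converges pointwise and stays bounded
by one. For almost every $q$, also $M$ and $M^{-1}$ converge boundedly almost
everywhere. So $\psi$ has the limits $\psi_\pm=U_\pm-\cS_\pm T$ in $L^2(Q)$,
where
\[
U_\pm(z,q)=M_\pm(z,q)^{-1}\int_{-b}^y(M_\pm f)\big(x-\kappa(y-y'),y'\big)\,dy' .
\]
This integral runs along the line $\ell$ through $z$ of direction $\theta(q)$.
The factors $c_\pm(\ell)$ from \eqref{cpm} cancel, and therefore $U_+=U_-$. Now
\eqref{cauchy} gives $\Pi\psi=\cC T$. Subtracting \eqref{Ghat} from
\eqref{Gtau} shows that $\mu_\tau=\psi+\cS(\chi_\tau T)$ on $\BT$, and the
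claim follows. It remains to estimate $\cB_\tau T^\sharp$.

\emph{Step 2: $\cC T^\sharp=-\Pi\cS T^\sharp$ for $y<\delta$.} On $\BT$ we have
$\im\kappa=\im p$. Hence, for any characteristic function $\chi(\xi,p)$ and for
$p\in\BT\cap\BC_\pm$, Plancherel's theorem gives
\begin{equation}\label{key}
\int_{-R}^R|\cS(\chi T^\sharp)(x,y,p)|^2dx\le C\int_{\pm\xi>0}\chi\,
e^{2(y-\delta)\xi\im p}\,|\widetilde T(\xi,p)|^2d\xi .
\end{equation}
Moreover, by (H3),
\begin{equation}\label{carl}
\int_{\BT\cap\BC_\pm}\int_{\pm\xi>0}|\widetilde T|^2\,d\xi\,dm\le C\norm f^2 .
\end{equation}
In particular $\cS T^\sharp$ is well defined for $y<\delta$.

Fix $z\in Q$ with $y<\delta$, and fix $\xi$ with $\pm\xi>0$ for which
\eqref{PW} holds. Let $V=0$ in $\BC_\mp$, and in $\BC_\pm$ let
\[
V(p)=M(z,p)^{-1}e^{\i\xi(x-\kappa y+p\delta)}\,\widetilde T(\xi,p).
\]
By \eqref{imkappa}, $0<\xi\im\kappa\le\xi\im p$ in $O_\pm$, so the exponential
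has modulus at most one there. If $\widetilde T(\xi,\cdot)/w$ is replaced by a
rational function in $H^2(\BC_\pm)$, then $V=O(|p|^{-3/4})$ in $O_\pm$, and
\eqref{cauchy} holds. Such functions are dense in $H^2(\BC_\pm)$. Both sides of
\eqref{cauchy} are continuous in the $H^2$ norm, by (H3) and because
$|q|^{-3/4}$ is square integrable over $|q|>1$. So \eqref{cauchy} holds for $V$
itself. Integrate it over $|\xi|<\Xi$ and let $\Xi\to\infty$. By
\eqref{Cbound}, \eqref{key} and \eqref{carl}, both sides converge in
$L^2(Q\cap\{y<\delta\})$, and we obtain the claim.

\emph{Step 3: the estimate.} By Step 2,
\[
\cB_\tau T^\sharp=
\begin{cases}
-\Pi\cS\big((1-\chi_\tau)T^\sharp\big),&y<\delta,\\
\cC T^\sharp+\Pi\cS(\chi_\tau T^\sharp),&y>\delta .
\end{cases}
\]
In the first case the cutoff imposes $\xi\im p>\tau$, and in the second it
imposes $\xi\im p\le\tau$. In both cases
$(y-\delta)\xi\im p\le(y-\delta)\tau$. We multiply \eqref{key} by
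$e^{-2\tau y}$, integrate in $y$ and $p$, and use \eqref{carl}. The terms
containing $\cS$ thus contribute at most $Ce^{-\tau\delta}\norm f$ to
$\|\cB_\tau T^\sharp\|_\tau$. So does the term $\cC T^\sharp$, by
\eqref{Cbound}, since it occurs only where $e^{-\tau y}\le e^{-\tau\delta}$.
\end{proof}

\subsection*{The remaining modes}
Call $v\in L^2(Q\times\BT)$ \emph{even} if $v(z,-1/p)=v(z,p)$, and \emph{odd}
if $v(z,-1/p)=-v(z,p)$. These conditions mean that $v_{-n}=(-1)^nv_n$ for all
$n$, respectively that $v_{-n}=-(-1)^nv_n$ for all $n$. Define
\[
\cE v=v_0+\sum_{n\ge1}v_n\big(p^n+(-p)^{-n}\big),\qquad
(K_\tau v)(\cdot,p)=G_p^\tau\big(\sigma a\,v(\cdot,p)\big).
\]
Thus $\cE v$ is the even function with the same nonnegative modes as $v$.

\begin{lemma}\label{reflect}
The series
\begin{equation}\label{R}
\cR_\tau=(I-K_\tau)\sum_{j=0}^\infty(\cE K_\tau)^j\cE
\end{equation}
converges in the operator norm induced by $\norm\cdot_\tau$, and its sum has
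norm at most $3\sqrt2$. Moreover, $\mu_\tau=\cR_\tau\Pi\mu_\tau$.
\end{lemma}

\begin{proof}
Since $|\sigma|\le1$ on $\BT$, \eqref{Gtaunorm} and \eqref{hyp} show that
$K_\tau$ has norm at most $1/2$. On $\BT$ the map $p\mapsto-1/p$ preserves
$\im p$, and hence $G^\tau_p$, while it changes the sign of $\sigma$. So
$K_\tau$ maps even functions to odd ones, and odd functions to even ones.

For any $v$ we have $\norm{\cE v}_\tau\le\sqrt2\norm v_\tau$. If $v$ is odd,
then $v_0=0$ and $|v_{-n}|=|v_n|$, so that $\norm{\cE v}_\tau=\norm v_\tau$.
Hence $\cE K_\tau$ maps the space of even functions to itself with norm at most
$1/2$. This proves the convergence, and the bound $\frac32\cdot2\cdot\sqrt2$.

Let $\mu^e$ and $\mu^o$ be the even and odd parts of $\mu_\tau$. The function
$G_p^\tau f$ is even, because $f$ does not depend on $p$. The odd part of the
second equation in \eqref{mueq} therefore reads $\mu^o+K_\tau\mu^e=0$. Thus
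$\mu_\tau=(I-K_\tau)\mu^e$, and
\[
\cE\Pi\mu_\tau=\cE\mu_\tau=(I-\cE K_\tau)\mu^e .
\]
Solving for $\mu^e$ by the Neumann series gives
$\mu_\tau=\cR_\tau\Pi\mu_\tau$.
\end{proof}

\begin{theorem}\label{layer}
Assume \eqref{hyp}. Compute $T^\flat$ from the data \eqref{data} by
\eqref{phragmen} and \eqref{split}, and let
\begin{equation}\label{ftau}
f_\tau=\int_\BT(\cD_p+\sigma a)\big(\cR_\tau\cB_\tau T^\flat\big)(\cdot,p)\,dm(p).
\end{equation}
Then, for $0<\delta'<\delta$ and $Q'=(-R,R)\times(-b,\delta')$,
\[
\norm{f_\tau-f}_{H^{-1}(Q')}\le Ce^{-\tau(\delta-\delta')}\norm f,\qquad\tau>0 .
\]
In particular, if the data vanish almost everywhere, then $f=0$ for
$y<\delta$.
\end{theorem}

\begin{proof}
Let $v=\cR_\tau\cB_\tau T^\flat-\mu_\tau$. By Lemma \ref{reflect},
$v=\cR_\tau(\cB_\tau T^\flat-\Pi\mu_\tau)$, and Lemma \ref{halflemma} gives
\[
\norm v_{L^2(Q'\times\BT)}\le e^{\tau\delta'}\norm v_\tau
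\le Ce^{-\tau(\delta-\delta')}\norm f .
\]
By \eqref{mueq}, $f_\tau-f=\int_\BT(\cD_p+\sigma a)v\,dm$. The operators
$\cD_p+\sigma a$ are bounded from $L^2(Q')$ to the Sobolev space $H^{-1}(Q')$,
uniformly for $p\in\BT$. This proves the estimate. If the data vanish, then
$T^\flat=0$, and $f_\tau=0$ for all $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
After an isometry of the plane we may assume that $\theta_0=(1,0)$, that
$L\subset\{y=d\}$, and that
\[
\Omega^+=\Omega\cap\{y<d\}\subset(-R,R)\times(0,d).
\]
The set $\Sigma$ of those $k$ for which the direction of $\ell(s,k)$ belongs to
$\Theta$ has density one at $0$.

A line $\ell(s,k)$ with $s+R|k|<d$ misses $\overline L$. By convexity, it
either misses $\Omega^+$, or meets $\Omega$ in a segment of $\Omega^+$ with both
endpoints on $\Lambda$. We may therefore replace $a$ and $f$ by
$\one_{\Omega^+}a$ and $\one_{\Omega^+}f$. After this, $X_af(\ell(s,k))$ is
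known whenever $k\in\Sigma$ and $s+R|k|<d$.

Set $y_0=0$ and
\begin{equation}\label{steps}
\delta_j=\min\Big\{\frac{d-y_j}3,\ \frac1{1+12\norm a_\infty}\Big\},\qquad
y_{j+1}=y_j+\delta_j .
\end{equation}
The sequence $y_j$ increases to $d$. Suppose that $f$ is known for $y<y_j$, as
it is when $j=0$. Let
\begin{gather*}
Q_j=[-R,R]\times[y_j-3\delta_j,y_j+3\delta_j],\\
a^{(j)}=\one_{Q_j}a,\qquad f^{(j)}=\one_{Q_j}\one_{y>y_j}f .
\end{gather*}
Consider $\ell=\ell(s,k)$ with $s<y_j+2\delta_j$, $k\in\Sigma$ and
$|k|<\delta_j/R$. Over $|x|\le R$ this line stays below the height
$y_j+3\delta_j\le d$. If it misses $Q_j$, then $X_{a^{(j)}}f^{(j)}(\ell)=0$.
Otherwise, let $\ell'$ be the ray of $\ell$ which follows $\ell\cap Q_j$. Then
\begin{equation}\label{strip}
X_{a^{(j)}}f^{(j)}(\ell)=\exp\Big(\int_{\ell'}a\,|dz|\Big)
\Big[X_af(\ell)-X_a(\one_{y<y_j}f)(\ell)\Big],
\end{equation}
and the right hand side is known.

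After a vertical translation by $y_j$, the pair $a^{(j)},f^{(j)}$ satisfies
\eqref{hyp} with $b=3\delta_j$, by \eqref{steps} and Proposition
\ref{factor}(i). Theorem \ref{layer} with $\delta=\delta_j$ recovers $f$ for
$y_j<y<y_{j+1}$. By induction $f$ is recovered in $\Omega^+$, and each compact
subset of $\Omega^+$ is reached after finitely many layers.
\end{proof}

\subsection*{Reconstruction procedure}
For $j=0,1,2,\dots$, with the layers defined by \eqref{steps}:
\begin{enumerate}
\item Remove the contribution of the previous layers by \eqref{strip}, and move
the origin to $(0,y_j)$. This gives data of the form \eqref{data}.
\item Compute $M=\exp(\sigma G_pa^{(j)})$ and the factors $c_\pm$ in
\eqref{cpm}.
\item Compute $\varphi(\xi,r)$ for $0<r<\delta_j$ from
\eqref{F0}--\eqref{phragmen}, and then $T^\flat$ from \eqref{split}.
\item Apply the operator \eqref{B}, and then the Neumann series \eqref{R}.
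\item Form $f_\tau$ by \eqref{ftau}. Its limit as $\tau\to\infty$, in the sense
of distributions in the layer, is $f$.
\end{enumerate}

\section{Support theorems}\label{sec:supp}

We first show that almost every attenuated projection of $f$ reaches the
supporting lines of $\supp f$. Below, $\theta^\perp$ is the rotation of $\theta$
by a right angle, in either one of the two senses.

\begin{prop}\label{edge}
Let $a$ be as in Theorem \ref{support}, and let $f\in L^2(\BR^2;\BC^N)$ be
nonzero with compact support. Put
$\beta(\theta)=\min\{z\cdot\theta^\perp:z\in\supp f\}$, and let $\eta>0$. Let
$\Theta$ be the set of directions $\theta$ such that $X_af$ vanishes on the
line $\{z\cdot\theta^\perp=s\}$, oriented by $\theta$, for almost every
$s<\beta(\theta)+\eta$. Then $\Theta$ has measure zero.
\end{prop}

\begin{proof}
Suppose that $\Theta$ has positive measure. The boundary of the convex hull of
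$\supp f$ contains at most countably many maximal segments. So $\Theta$ has a
density point $\theta_0$ for which the minimum defining $\beta(\theta_0)$ is
attained at a single point. After an isometry, $\theta_0=(1,0)$,
$\theta_0^\perp=(0,1)$, and $\supp f\cap\{y\le0\}=\{0\}$. Since $\beta$ is
continuous, there are $s_0>0$ and a set $\Sigma$ of density one at $0$ such
that
\[
X_af(\ell(s,k))=0\qquad\text{for }k\in\Sigma\text{ and almost every }s<s_0 .
\]

These properties persist when $a$ and $f$ are replaced by $ra(r\,\cdot)$ and
$f(r\,\cdot)$, with $0<r<1$. Let $Q=[-1,1]^2$ and $B=\{|z|<1/2\}$. Let $\omega$
be a real smooth function supported in $Q$ and equal to one on $B$. We take $r$
so small that, for the rescaled $a$, we have $4\norm{\omega a}_\infty\le1$ and
Proposition \ref{factor} applies to $\omega a$. Then the pair $\omega a$,
$\one_Bf$ satisfies \eqref{hyp}.

On the compact set $\supp f\setminus B$, the coordinate $y$ has a positive
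lower bound. Hence, if $\delta<s_0/2$ and $|k|$ are small, the lines
$\ell(s,k)$ with $s<2\delta$ meet $\supp f$ only in $B$. On a segment
$\ell\cap B$, the weights $W$ of $a$ and of $\omega a$ solve the same equation,
so they differ by a constant invertible factor on the left. Thus
$X_{\omega a}(\one_Bf)(\ell(s,k))=0$ for small $k\in\Sigma$ and almost every
$s<2\delta$. By Theorem \ref{layer}, $f=0$ in $B\cap\{y<\delta\}$. This
contradicts $0\in\supp f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{support}]
The set $\cU_0$ of lines in $\cU$ which miss $\supp f$ is open and nonempty. It
suffices to show that it is closed in $\cU$. Suppose that
$\ell_0\in\cU\cap\overline{\cU_0}$ contains a point $z_0\in\supp f$. Since $\cU$
is open, there are $\eta>0$ and $\ell_1\in\cU_0$ such that
$\operatorname{dist}(z_0,\ell_1)<\eta$, and such that every translate of
$\ell_1$ by a distance at most $\eta$ belongs to $\cU$.

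Let $f_1$ be the restriction of $f$ to the half-plane bounded by $\ell_1$ which
contains $z_0$. Let $\ell_2$ be the translate of $\ell_1$ nearest to $\ell_1$
which meets $\supp f_1$. Then $\ell_2$ is a supporting line of $\supp f_1$, it
belongs to $\cU$, and it misses $\supp(f-f_1)$. Hence $X_af_1=X_af=0$ on almost
every line near $\ell_2$. By Fubini's theorem and the continuity of $\beta$,
this contradicts Proposition \ref{edge} for $f_1$.
\end{proof}

We end with the non-abelian $X$-ray transform $C_a(\ell)$. This is the outgoing
value on $\ell$ of the solution $Y_a$ to $\theta\cdot\nabla Y_a+aY_a=0$ with
incoming value $I$. Local uniqueness for this transform is known in dimension
at least three \cite{PSUZ}, and for real analytic $a$ \cite{CJR}.

\begin{cor}
Let $a_1,a_2$ be compactly supported, H\"older continuous matrix functions on
$\BR^2$. Let $\cU$ be an open connected set of oriented lines, one of which
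misses $\supp(a_1-a_2)$. If $C_{a_1}=C_{a_2}$ in $\cU$, then $a_1=a_2$ on every
line of $\cU$.
\end{cor}

\begin{proof}
We use the standard pseudo-linearization, as in \cite{PSUZ}. The function
$Z=Y_{a_1}Y_{a_2}^{-1}-I$ solves
\[
\theta\cdot\nabla Z+a_1Z-Za_2=a_2-a_1 .
\]
Its incoming value is zero, and so is its outgoing value on the lines of $\cU$.
Apply Theorem \ref{support}(ii) in $\BC^{N\times N}$, with the attenuation
$Z\mapsto a_1Z-Za_2$ and the source $a_2-a_1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{aizenberg} L.~Aizenberg, \emph{Carleman's Formulas in Complex
Analysis}, Kluwer, 1993.

\bibitem{AnderssonBoman} J.~Andersson and J.~Boman, \emph{Stability estimates
with a priori bound for the inverse local Radon transform}, arXiv:1405.3922.

\bibitem{AB} E.~V.~Arbuzov and A.~L.~Bukhgeim, \emph{Carleman's formulas for
$A$-analytic functions in a half-plane}, J. Inverse Ill-Posed Probl.
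\textbf{5} (1997).

\bibitem{ABK} E.~V.~Arbuzov, A.~L.~Bukhgeim and S.~G.~Kazantsev,
\emph{Two-dimensional tomography problems and the theory of $A$-analytic
functions}, Siberian Adv. Math. \textbf{8} (1998), 1--20.

\bibitem{ABHN} W.~Arendt, C.~Batty, M.~Hieber and F.~Neubrander,
\emph{Vector-valued Laplace Transforms and Cauchy Problems}, Birkh\"auser,
2001.

\bibitem{bal} G.~Bal, \emph{On the attenuated Radon transform with full and
partial measurements}, Inverse Problems \textbf{20} (2004), 399--418.

\bibitem{boman93} J.~Boman, \emph{An example of non-uniqueness for a
generalized Radon transform}, J. Anal. Math. \textbf{61} (1993), 395--401.

\bibitem{boman10} J.~Boman, \emph{A local uniqueness theorem for weighted Radon
transforms}, Inverse Probl. Imaging \textbf{4} (2010), 631--637.

\bibitem{boman11} J.~Boman, \emph{Local non-injectivity for weighted Radon
transforms}, Contemp. Math. \textbf{559} (2011), 39--47.

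\bibitem{BQ} J.~Boman and E.~T.~Quinto, \emph{Support theorems for
real-analytic Radon transforms}, Duke Math. J. \textbf{55} (1987), 943--948.

\bibitem{BS} J.~Boman and J.-O.~Str\"omberg, \emph{Novikov's inversion formula
for the attenuated Radon transform---a new approach}, J. Geom. Anal.
\textbf{14} (2004), 185--198.

\bibitem{CDR} P.~Caro, D.~Dos Santos Ferreira and A.~Ruiz, \emph{Stability
estimates for the Radon transform with restricted data and applications},
arXiv:1211.1887.

\bibitem{CJR} H.~Chihara, S.~R.~Jathar and J.~Railo, \emph{The matrix weighted
real-analytic double fibration transforms}, Ann. Fenn. Math. \textbf{51}
(2026), 353--376.

\bibitem{DO} E.~Dinny\'es and T.~\'Odor, \emph{Local support theorem for the
exponential Radon transform}, arXiv:2309.00998.

\bibitem{duren} P.~L.~Duren, \emph{Theory of $H^p$ Spaces}, Academic Press,
1970.

\bibitem{faddeev} L.~D.~Faddeev, \emph{Increasing solutions of the
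Schr\"odinger equation}, Soviet Phys. Dokl. \textbf{10} (1966), 1033--1035.

\bibitem{FST} H.~Fujiwara, K.~Sadiq and A.~Tamasan, \emph{Partial inversion of
the 2D attenuated $X$-ray transform with data on an arc}, arXiv:1710.07676.

\bibitem{FST21} H.~Fujiwara, K.~Sadiq and A.~Tamasan, \emph{A source
reconstruction method in two dimensional radiative transport using boundary
data measured on an arc}, arXiv:2105.04634.

\bibitem{FST23} H.~Fujiwara, K.~Sadiq and A.~Tamasan, \emph{Numerical
reconstruction of radiative sources from partial boundary measurements},
arXiv:2203.04565.

\bibitem{garnett} J.~B.~Garnett, \emph{Bounded Analytic Functions}, Academic
Press, 1981.

\bibitem{JR} S.~R.~Jathar and J.~Railo, \emph{Double fibration transforms:
geometry and microlocal analysis}, arXiv:2611.01760.

\bibitem{MST} M.~Mazzucchelli, M.~Salo and L.~Tzou, \emph{A general support
theorem for analytic double fibration transforms}, arXiv:2306.05906.

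\bibitem{musk} N.~I.~Muskhelishvili, \emph{Singular Integral Equations},
Noordhoff, 1953.

\bibitem{natterer} F.~Natterer, \emph{The Mathematics of Computerized
Tomography}, Wiley--Teubner, 1986.

\bibitem{novikov} R.~G.~Novikov, \emph{An inversion formula for the attenuated
X-ray transformation}, Ark. Mat. \textbf{40} (2002), 145--167.

\bibitem{novikovNA} R.~G.~Novikov, \emph{On determination of a gauge field on
$\BR^d$ from its non-abelian Radon transform along oriented straight lines},
J. Inst. Math. Jussieu \textbf{1} (2002), 559--629.

\bibitem{PSUZ} G.~P.~Paternain, M.~Salo, G.~Uhlmann and H.~Zhou, \emph{The
geodesic X-ray transform with matrix weights}, Amer. J. Math. \textbf{141}
(2019), 1707--1750.

\bibitem{rullgard} H.~Rullg{\aa}rd, \emph{Stability of the inverse problem for
the attenuated Radon transform with $180^\circ$ data}, Inverse Problems
\textbf{20} (2004), 781--797.

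\bibitem{strichartz} R.~S.~Strichartz, \emph{Radon inversion---variations on a
theme}, Amer. Math. Monthly \textbf{89} (1982), 377--384.

\end{thebibliography}

\end{document}
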